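\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\renewcommand{\P}{\mathbb P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\fb}{\mathfrak b}

\begin{document}

\title{The Severi varieties of an abelian surface}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The integral curves of a fixed homology class and geometric genus on an abelian surface form a Severi variety. We determine its irreducible components for a general polarized abelian surface, in every class and every genus. A component is determined by the finite group of line bundles on the surface that become trivial on the normalizations of its curves. The case of primitive classes is due to Zahariuc.
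\end{abstract}

\section{Introduction}

Severi asserted in 1921 that the integral plane curves of a given degree and geometric genus form an irreducible family, and Harris \cite{Ha} proved it. On another surface, the \emph{Severi problem} asks for the irreducible components of the corresponding family. There are answers for many toric surfaces \cite{CHT25} and, in the primitive class, for abelian surfaces \cite{Za}. On a general abelian surface all curves in the primitive class are integral. In a multiple class a curve can break into pieces or become a multiple cover, and to our knowledge no classification was available. We solve the problem here for all classes.

Let $A=\C^2/\Lambda$ be an abelian surface and let $\beta\in H_2(A,\Z)=\bigwedge^2\Lambda$ be the class of an ample curve. In a suitable basis of $\Lambda$, which we call \emph{adapted},
\[
\beta=d_1\,a_1\wedge b_1+d_2\,a_2\wedge b_2,\qquad d_1\mid d_2 .
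\]
The pair $(d_1,d_2)$ is the \emph{type} of $\beta$, and $\beta$ is primitive when $d_1=1$. Curves in the class $\beta$ have arithmetic genus $d+1$, where $d=d_1d_2$. The \emph{Severi variety} $V_g(A,\beta)$ parameterizes the integral ones of geometric genus $g$.

A related question appears in the computation by George and Inchiostro \cite{GI} of the cluster modular group of the dimer model. They study a group of divisor classes on a toric surface through the translations it induces on the Jacobian of a generic curve. Their main step is that a non-trivial line bundle stays non-trivial on a generic hyperplane section of positive genus. One can ask the same question for the generic curve $C$ of a component $V\subset V_g(A,\beta)$. Now the restriction map
\[
\operatorname{Pic}^0(A)\to \operatorname{Pic}^0(\widetilde C)
\]
to the normalization can have a kernel, and we use this kernel as an invariant of $V$. It is the character group of $\Lambda/\psi(V)$, where
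\[
\psi(V):=\operatorname{image}\big(H_1(\widetilde C,\Z)\to\Lambda\big).
\]

Call a sublattice $\Lambda'\subseteq\Lambda$ of finite index \emph{$g$-admissible} if $\beta\in\bigwedge^2\Lambda'$ and the type $(d_1',d_2')$ of $\beta$ in $\Lambda'$ satisfies
\[
d_1'd_2'\ge g-1,\qquad\text{and}\qquad d_1'=1\ \text{ if } g=3 .
\]
Our main result is that $\psi$ is a complete invariant.

\begin{theorem}[cf.\ Proposition \ref{surj} and Theorem \ref{inj}]\label{main}
Let $(A,\beta)$ be a general polarized complex abelian surface of any type, and let $g\ge3$. Then $\psi$ is a bijection from the irreducible components of $V_g(A,\beta)$ to the $g$-admissible sublattices of $\Lambda$.
\end{theorem}

The case $g=2$ is classical: by the Torelli theorem, the components correspond to the sublattices in which $\beta$ has type $(1,1)$. If $\beta\in\bigwedge^2\Lambda'$ then $d_1'd_2'=d/[\Lambda:\Lambda']$, and every prime factor of $d$ occurs as an index. This gives a numerical criterion.

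\begin{corollary}
Suppose $4\le g\le d+1$, and let $p$ be the least prime factor of $d$. Then $V_g(A,\beta)$ is irreducible if and only if $g>d/p+1$.
\end{corollary}

\begin{remark}
We fix the homology class of the curves and not their linear system. In a fixed linear system, Theorem \ref{main} classifies the components up to the finitely many translations that preserve the system.
\end{remark}

Surjectivity of $\psi$ is proved in Section \ref{sec:surj}, by smoothing the nodes of a curve of genus two. Injectivity is proved in Section \ref{sec:inj} from two technical results. The first lets us argue by induction on the genus.

\begin{theorem}[cf.\ Theorem \ref{drop}]
For $g\ge4$, the closure of every component of $V_g(A,\beta)$ contains a component of $V_{g-1}(A,\beta)$.
\end{theorem}

Informally, when $A$ degenerates to a $\C^*$-extension of an elliptic curve $E$, a curve in $A$ breaks into covers of $E$ joined by long cylinders. Each cover must satisfy one condition: its divisor at infinity is a prescribed point of its Jacobian. We compute with these divisors and reduce to a smallest building block. This is a cover of genus two with two points at infinity, and it can be pinched by a suitable choice of cusp on a modular curve. This occupies Section \ref{sec:drop}. The second technical result, Theorem \ref{mono}, describes how the nodes of genus three curves are permuted. It is proved in Section \ref{sec:mono}.

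The division into degeneration and monodromy goes back to Severi and Harris. Our degenerate curves are the pearl diagrams of Blomme \cite{Bl}, a version of the floor diagrams of Brugall\'e and Mikhalkin. The idea of lowering the genus by moving elevators is due to Christ, He and Tyomkin \cite{CHT23}. The invariant $\psi$ is that of Zahariuc \cite{Za}, whose theorem is the case $d_1=1$ of Theorem \ref{main}; our proof does not assume it. Lang and Tyomkin \cite{LT} introduced the toric analogue of $\psi$, and the classes of nodes used below are analogous to those of Lang \cite{La}.

\paragraph{Multiples of a principal polarization.}
Let $\beta$ have type $(p,p)$ with $p$ prime. There are $N=p^3+p^2+p+1$ sublattices of index $p$, and $\beta$ has type $(1,p)$ in each. So $V_g(A,\beta)$ has $N$ components for $g=3$, has $N+1$ components for $4\le g\le p+1$, and is irreducible for $p+2\le g\le p^2+1$.

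\paragraph{The Kummer quartic.}
For $p=2$ the curves are double covers of plane sections of the Kummer quartic. In genus $4$ we get the planes through one of its $16$ nodes, which form a single family up to translation. In genus $3$ we get the planes through two nodes, and these $120$ pencils form $15$ families up to translation.

\section{Background}

\paragraph{Some basic notation.}
It is enough to prove Theorem \ref{main} for very general $A$, since the number of components with each value of $\psi$ is constant on a Zariski open set of moduli. So $A$ is very general, and in particular simple, unless it is explicitly allowed to vary. A \emph{double point} of a map $f:C\to A$ is a pair $x\ne y$ with $f(x)=f(y)$. Its \emph{class} is the image in $\Lambda/f_*H_1(C,\Z)$ of a path from $x$ to $y$, defined up to sign.

\subsection{Severi varieties}
We use the following facts. For the first two see \cite{DS}, and for the third \cite{Pi}.
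\begin{enumerate}
\item[(F1)] On any abelian surface, $V_g(A,\beta)$ is empty or of pure dimension $g$. At a general point of a family of such curves, contraction with the holomorphic $2$-form embeds the tangent space in $H^0(\widetilde C,K)$.
\item[(F2)] The nodes of an integral nodal curve can be smoothed independently. If the curve has geometric genus $g_0$, then near it the closure of $V_g(A,\beta)$ is a union of smooth branches, one for each set of $g-g_0$ nodes to be smoothed.
\item[(F3)] A hyperelliptic curve mapped birationally onto its image in an abelian variety deforms, as a hyperelliptic curve, only by translation.
\end{enumerate}
Smoothing a node adds its class to the lattice $\psi$.

Let $\cW$ be the space of pairs $(A,f:C\to A)$ up to translation, where $A$ varies, $C$ is smooth of genus $g$ and $f_*[C]=\beta$. A component of $V_g(A,\beta)$ determines a component $\cV$ of $\cW$, of dimension $g+1$.

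\subsection{Genus two covers of an elliptic curve}\label{sec:kani}
See \cite{Ka} for this subsection. Let $\pi:C\to E$ be a cover of genus two, with Jacobian $J$, and let $B\subset J$ be the identity component of the kernel of the norm. Let $E'\to E$ be the maximal unramified subcover, and let $a\ge 2$ be the degree of $C\to E'$. For fixed $E'$ and $a$, such covers are parameterized up to translation by an open subset of a connected modular curve, which records $B$ with a level structure. The other points of the compactified modular curve are of two kinds:
\begin{itemize}
\item unions $E_1\cup E_2$ of two unramified covers of $E$ meeting at one point; such points exist for every $a$;
\item cusps, where $C$ becomes irreducible with one node. Every primitive class in $H_1(B,\Z)$ is the vanishing cycle along some path to a cusp.
\end{itemize}

\subsection{Limit curves}\label{sec:limit}
Fix an adapted basis and give $A$ the periods
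\[
a_1=(1,0),\quad a_2=(0,1),\quad b_1=(\tau,\eta),\quad b_2=\Big(\zeta,\frac{\log t}{2\pi i}\Big),
\]
with $t$ small. The Riemann relation is $d_1\eta=d_2\zeta$. As $t\to0$, the surface tends to the $\C^*$-extension of $E=\C/\langle1,\tau\rangle$ with class $\eta$. We always take $(\tau,\eta)$ very general.

Let $\omega_1,\omega_2$ be the pullbacks of the two coordinate forms. A family in $\cW$ with $t\to0$ converges to a stable curve $C_0$ with two sections of its dualizing sheaf. We call $C_0$ a \emph{limit curve}. Its dual graph $\Gamma$ carries the following data.
\begin{itemize}
\item On each component $C_v$, the form $\omega_1$ integrates to a map $\pi_v:C_v\to E$. We call $v$ a \emph{floor} if $\pi_v$ is not constant.
\item The periods of $\omega_2$ on the vanishing cycles form an integer flow on $\Gamma$. We orient the edges so that these \emph{weights} satisfy $w_e\ge0$. Edges of positive weight are \emph{elevators}.
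\item The coefficient of $b_2$ gives a cocycle $k_e$ of \emph{winding numbers}. The images in $E$ of the two ends of $e$ are $x_e$ and $x_e+k_e\zeta$.
\end{itemize}
We have $\sum_v\deg\pi_v=d_1$ and $\sum_e w_ek_e=d_2$. If $q_e\in C_v$ are the ends of the edges at $v$, with signs given by the orientation, then
\begin{equation}\label{divisor}
\sum_e\pm w_e\,q_e\ \sim\ \pi_v^*\eta .
\end{equation}
The curves with given discrete data that satisfy these conditions form a \emph{stratum}.

To describe $\cW$ near such a curve we use plumbing coordinates \cite[Chapter III]{Fay}. Let $t_e$ be the smoothing parameters of the nodes, and treat $\tau,\eta,\zeta,t$ as independent variables. Choose $A$-cycles in the smooth locus of $C_0$ whose span contains the vanishing cycles. Their periods determine $\omega_1,\omega_2$ holomorphically on the deformation space, and $\cW$ is cut out by the $2g$ equations that prescribe the $B$-periods. For a cycle $\gamma$ of $\Gamma$, the equation for $\omega_2$ is
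\begin{equation}\label{monomial}
\prod_{e\in\gamma}t_e^{\pm w_e}\cdot(\text{unit})=t^{k(\gamma)} .
\end{equation}
The other equations are holomorphic, and we count \eqref{monomial} among them when $\gamma$ is a loop of weight zero.

We say that $C_0$ is \emph{regular} if it has at most one edge of weight zero, and the holomorphic equations have independent differentials when restricted to the locus where all $t_e$ vanish. The \emph{length polytope} consists of the vectors $l\geq0$ with $\sum_{e\in\gamma}\pm w_el_e=k(\gamma)$ for all $\gamma$. A point of it assigns \emph{heights} in $\R/\Z$ to the vertices, with the edge $e$ rising by $w_el_e$.

\begin{lemma}\label{local}
Let $C_0$ be a regular limit curve of $\cV$.
\begin{enumerate}
\item For each face of the length polytope, the limit curves of $\cV$ fill an open subset of the stratum obtained by smoothing the nodes whose lengths vanish on that face.
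\item If $w_e=0$, the closure of $\cV$ contains a divisor along which $t\ne0$ and exactly the node $e$ persists. The closure of $\cW$ is smooth along it.
\end{enumerate}
\end{lemma}

\begin{proof}
Solve the holomorphic equations for variables other than the $t_e$ and $t$. The exponent vectors of the remaining equations \eqref{monomial} are independent, so their units can be absorbed by rescaling the $t_e$. Then $\cW$ is locally the product of a polydisc with a finite union of translates of a subtorus, and $\cV$ contains one of these branches. The boundary strata of the branch over $t=0$ correspond to the faces of the length polytope. If $w_e=0$, then $t_e$ occurs in no equation.
\end{proof}

The limit curves of $\cV$ form a closed analytic set. So if they fill an open subset of an irreducible component of a stratum, they include its whole closure.

A \emph{pearl diagram} is a limit curve in which all components are elliptic floors and all edges are elevators. Pushed to $E$, the conditions \eqref{divisor} give one linear equation in the $x_e,\eta,\zeta$ for each floor. These are independent because $\Gamma$ is connected, so pearl diagrams are regular. For fixed $(\tau,\eta)$, each component of their stratum is an open subset of a torsor under an abelian variety. Its tangent directions are given by the cycles $\mu$ of $\Gamma$, which move $x_e$ by $\mu_e/w_e$.

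\section{Surjectivity of $\psi$}\label{sec:surj}

We first check that $\Lambda'=\psi(V)$ is admissible. The curves of $V$ lift to $A'=\C^2/\Lambda'$, so $\beta\in\bigwedge^2\Lambda'$ and $g\le d_1'd_2'+1$. If $g=3$, the kernel of $\operatorname{Jac}\widetilde C\to A'$ is an elliptic curve. The induced polarizations on complementary subvarieties of a Jacobian have isomorphic kernels \cite[\S12.1]{BL}, so $d_1'=1$.

For an adapted basis $\fb$ of $\Lambda$, put
\[
\Lambda_\fb=\langle d_1a_1,\,d_2a_2,\,b_1,\,b_2\rangle,\qquad H=\Lambda/\Lambda_\fb\cong\Z/d_1\oplus\Z/d_2 .
\]
The class $\beta$ is a principal polarization on $\C^2/\Lambda_\fb$, which is therefore the Jacobian of a genus two curve $\Theta$. Let $\Theta_\fb$ be the image of $\Theta$ in $A$.

\begin{lemma}\label{nodal}
The map $\Theta\to\Theta_\fb$ is birational and $\Theta_\fb$ is nodal. Its nodes can be labeled by $H\setminus\{0\}$ so that the node $h$ has class $\pm h$.
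\end{lemma}

\begin{proof}
The group $H$ lies in the real subtorus spanned by a primitive Lagrangian sublattice of $\Lambda_\fb$. All such sublattices are equivalent under the symplectic group, and nodality is an open condition. So it suffices to treat one curve $\Theta$ and one such subtorus. The following choice imitates the Harnack curves of \cite{KO}.

Let $\Theta$ be the double of a one-holed torus $S$, with antiholomorphic involution $\sigma$. The classes $\gamma-\sigma\gamma$ form a primitive Lagrangian sublattice. The map $x\mapsto[x-\sigma x]$ sends $S$ to the corresponding subtorus, collapses $\partial S$ to $0$, and is an isomorphism on $H_1$. It therefore has degree $\pm1$ and is onto, and the same holds for $\sigma S$. So for $h\ne0$ the equation $x-y=h$ has two distinct solutions with $y=\sigma x$. Since $\Theta^2=2$, these are all the solutions and they are transversal. There are no triple points, because $x$ determines $y$.
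\end{proof}

For $T\subseteq H\setminus\{0\}$, let $V_\fb(T)$ be the component obtained by smoothing the nodes in $T$. It has genus $|T|+2$ and lattice $\Lambda_\fb+\langle T\rangle$.

\begin{proposition}\label{surj}
Every $g$-admissible lattice $\Lambda'$ is in the image of $\psi$.
\end{proposition}

\begin{proof}
Apply the construction to $A'$. Admissibility says that the group $H'$ is generated by some set $T$ of $g-2$ non-zero elements. This gives a component of $V_g(A',\beta)$ with lattice $\Lambda'$. If its general member did not map birationally to $A$, the images would form a $g$-dimensional family of curves of smaller genus, contrary to (F1).
\end{proof}

\section{Injectivity of $\psi$}\label{sec:inj}

Passing to $A'$, we need only consider components with $\psi(V)=\Lambda$. We call these \emph{full}. The next two results are proved in Sections \ref{sec:drop} and \ref{sec:mono}.

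\begin{theorem}\label{drop}
Let $g\ge4$ and let $V$ be a component of $V_g(A,\beta)$. Its closure contains a component $V'$ of $V_{g-1}(A,\beta)$ such that $\psi(V)/\psi(V')$ is cyclic.
\end{theorem}

\begin{theorem}\label{mono}\leavevmode
\begin{enumerate}
\item In type $(1,d)$ with $d\ge2$, there is exactly one full component of genus three.
\item In any type, and for any $h\in H\setminus\{0\}$, the monodromy of $V_\fb(\{h\})$ is transitive on the nodes of any given non-zero class.
\item If $h$ has order $d_2\ge3$, this monodromy contains every transposition of two nodes of the same class.
\end{enumerate}
\end{theorem}

A loop in $V_\fb(\{h\})$ permutes the branches in (F2). So if $h\in T$, we may apply its monodromy to $T\setminus\{h\}$ without changing $V_\fb(T)$.

\begin{lemma}\label{four}
Suppose $d_1>1$. The component $V_\fb(\{h,h'\})$ is the same for all adapted bases $\fb$ and all generating pairs $h,h'$ of $H$.
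\end{lemma}

\begin{proof}
Put $\Lambda_3=\Lambda_\fb+\langle h\rangle$. By parts 1 and 2 of Theorem \ref{mono}, the component depends only on $\Lambda_3$ and on $\pm h'\in\Lambda/\Lambda_3$. We denote it by $V(\Lambda_3,h')$.

In particular it is unchanged by Nielsen moves on $(h,h')$, and by replacing $h$ with another generator of $\langle h\rangle$. Generating pairs of $H$ are classified up to Nielsen moves by their determinant in $(\Z/d_1)^*/\pm1$, and the second operation changes the determinant arbitrarily. So the component depends only on $\fb$. Call it $V_\fb$. We have
\[
V_\fb=V(\langle d_1a_1,b_1,a_2,b_2\rangle,\,a_1)=V(\langle a_1,b_1,d_2a_2,b_2\rangle,\,a_2).
\]
Thus $V_\fb$ is unchanged when $SL_2(\Z)$ acts on $(a_2,b_2)$ or on $(a_1,b_1)$.

Let $\fb'$ be another adapted basis and let $\chi:\Lambda\to\Z$ be the coefficient of $a_1'$. Let $\Lambda_3'$ be the kernel of $\chi$ modulo $d_1$, so that $V_{\fb'}=V(\Lambda_3',a_1')$. Acting on $\fb$ as above, we may assume $\chi(b_1)=\chi(b_2)=0$. Then $\Lambda_\fb\subset\Lambda_3'$. The quotient is cyclic, since otherwise $d_1a_1$ and $d_2a_2$ would be divisible by a common prime in $\Lambda_3'$, whereas $\beta$ is primitive there. Take for $h$ a generator of this quotient and for $h'$ the image of $a_1'$. Then $V_\fb=V(\Lambda_3',a_1')=V_{\fb'}$.
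\end{proof}

\begin{lemma}\label{normal}
Suppose $d_2\ge3$ and $T$ generates $H$. Without changing $V_\fb(T)$, we can arrange that $T$ contains a generator of $H$ if $d_1=1$, and two elements of order $d_2$ that generate $H$ if $d_1>1$.
\end{lemma}

\begin{proof}
Let $h'\in T$ have the largest order. If this order is less than $d_2$, it is not divisible by the order of some $h\in T$. Then $h'\notin\langle h\rangle$, and some $h'+jh$ has larger order than $h'$. By Theorem \ref{mono}(2) we can change $T$ so that it contains this element. The other elements may move, but the new set still generates $H$, because $\psi$ is unchanged. Repeating this, we obtain $h_1\in T$ of order $d_2$, which settles the case $d_1=1$.

Suppose $d_1>1$. By Theorem \ref{mono}(3), we may now exchange any other element of $T$ for an unused non-zero element of its $\langle h_1\rangle$-coset, leaving the rest of $T$ alone. Every coset contains an element of order $d_2$, so we may assume that $T$ contains such an element $h_2\notin\langle h_1\rangle$. Choose $T$ and $h_2$ with $\langle h_1,h_2\rangle$ as large as possible.

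Suppose that $h_3\in T$ lies outside $\langle h_1,h_2\rangle$. Since $H/\langle h_1\rangle$ is cyclic, some $h_3+jh_2$ generates the image of $\langle h_2,h_3\rangle$ in it. An exchange in an $\langle h_2\rangle$-coset brings this element into $T$. An exchange in its $\langle h_1\rangle$-coset then replaces it by an element of order $d_2$. If the element we want is already in $T$, no exchange is needed. This contradicts maximality.
\end{proof}

\begin{theorem}\label{inj}
For $g\ge3$, the variety $V_g(A,\beta)$ has at most one full component.
\end{theorem}

\begin{proof}
We use induction on $g$, for all types at once, starting from Theorem \ref{mono}(1). Let $V$ be full of genus $g\ge4$. Take $V'$ as in Theorem \ref{drop}, and write $\Lambda=\Lambda'+\Z c$ with $\Lambda'=\psi(V')$. Using $SL_2(\Z)\times SL_2(\Z)$, choose an adapted basis $\fb'$ of $\Lambda'$ with $c\in\Q a_1'+\Q a_2'$. By induction and the proof of Proposition \ref{surj}, the closure of $V'$ contains the image of $\Theta_{\fb'}$. The Smith normal form of
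\[
\langle d_1'a_1',d_2'a_2'\rangle\subset\langle a_1',a_2',c\rangle
\]
gives an adapted basis $\fb$ of $\Lambda$ with $\Lambda_\fb=\Lambda'_{\fb'}$. So the closure of $V$ contains $\Theta_\fb$. By Lemma \ref{nodal} and (F2), $V=V_\fb(T)$ for a generating set $T$.

Suppose $d_1=1$. Then $d_2\ge g-1\ge3$. By Lemma \ref{normal}, $V$ is obtained from the full component of genus three by smoothing $g-3$ nodes. By Theorem \ref{mono}(3), the choice of nodes does not matter.

In type $(2,2)$, the case $g=4$ is Lemma \ref{four}, and the case $g=5$ is the irreducible family of smooth curves.

In the remaining cases $d_1>1$ and $d_2\ge3$. By Lemmas \ref{four} and \ref{normal}, $V$ is obtained by smoothing $g-4$ nodes from one fixed component $V_\fb(\{h_1,h_2\})$, where $h_1,h_2$ have order $d_2$. It remains to see that the monodromy of this component is the full symmetric group of $H\setminus\{0,h_1,h_2\}$.

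The transposition of two such elements in the same $\langle h_1\rangle$-coset is realized in $V_\fb(\{h_1\})$. It fixes $h_2$, so it is also realized in $V_\fb(\{h_1,h_2\})$. The same holds with the indices exchanged. Every $\langle h_2\rangle$-coset meets every $\langle h_1\rangle$-coset in $d_2/d_1$ elements. So the $\langle h_1\rangle$-cosets are all connected through $h_1+\langle h_2\rangle$ if $d_2>d_1$, and through $2h_1+\langle h_2\rangle$ if $d_1=d_2\ge3$. These transpositions therefore generate the symmetric group.
\end{proof}

\section{Proof of Theorem \ref{drop}}\label{sec:drop}

Fix $g\ge4$ and the component $\cV\subset\cW$ determined by $V$. We say that $\cV$ \emph{drops genus} if its closure contains a divisor of maps from irreducible one-nodal curves, such that the normalizations are immersed and the closure of $\cW$ is smooth along the divisor.

The divisors we find will come from Lemma \ref{local}(2), with normalizations close to a pearl diagram. Such curves are immersed, because on a pearl diagram $\omega_1$ is non-zero away from the nodes and $\omega_2$ has a residue at every node.

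\begin{lemma}\label{enough}
If $\cV$ drops genus, then Theorem \ref{drop} holds for $V$.
\end{lemma}

\begin{proof}
The divisor has dimension $g$. Suppose that its general normalization is an $m$-fold cover of a curve of geometric genus $g'$, with $m\ge2$. The cover is unramified, so $g-2=m(g'-1)$. The image depends on $g'+1$ parameters and the node on at most one more, so $g\le g'+2$. This forces $m=g'=2$ and $g=4$. The divisor then lies in the closure of the family of double covers of genus two curves with two branch points, which has dimension $5=g+1$. By smoothness that family is $\cV$, which is absurd.

So the normalizations are birational onto their images and have finitely many double points. They fill a $g$-dimensional family, which by (F1) dominates the moduli of $A$ and gives a component of $V_{g-1}(A,\beta)$. The components of $\cV$ over $A$ are permuted transitively as $A$ varies, so each has such a degeneration. The class of the node generates $\psi(V)/\psi(V')$.
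\end{proof}

\subsection{Existence of pearl diagrams}

\begin{lemma}\label{pearl}
Some limit curve of $\cV$ is a pearl diagram.
\end{lemma}

\begin{proof}
After a base change in $t$, choose $g$ sections of the family of surfaces. We require that their heights be distinct and that their limits in $E$ be linearly independent in the $\Q$-vector space $E/(\text{torsion}+\Q\eta)$. Such choices are Zariski dense, so we may assume that a family of curves of $\cV$, suitably translated, passes through the sections. Let $C_0$ be its limit, with $n$ floors.

Call the connected components of $\Gamma\setminus\{\text{floors}\}$ \emph{vertical pieces}. A piece $Z$ lies over a single point $x_Z$ of $E$, up to multiples of $\zeta$. At most $n$ sections have the height of a floor. Each of the others lies on a vertical piece that contains an elevator.

By \eqref{divisor}, the chain $(w_ex_e)$ is a cycle of $\Gamma$ with values in the vector space above. So the rational cycles that are proportional to $w$ on every vertical piece form a space of dimension at least $g-n$. But $b_1(\Gamma)\le g-n$, since floors have positive genus. Equality therefore holds throughout. The floors are elliptic and have distinct heights, the other components are rational, and every cycle is proportional to $w$ on each vertical piece.

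It follows that edges of weight zero are bridges. Also, a simple cycle through one elevator of a piece passes through all its elevators, so a rational component meets at most two elevators. By stability, it remains only to exclude bridges.

Consider a maximal tree of bridges. It meets at most one floor, because the heights are distinct. It meets at most one rational component carrying elevators, because no cycle crosses a bridge. So it is a single edge $e$ joining one of each. At this node $\omega_1$ is non-zero on the floor, while $\omega_1=0$ and $\omega_2\ne0$ on the rational component. Thus the two branches are transversal.

Let $\beta'\in\bigwedge^2\Lambda$ be the class of the part of the curve on one side of $e$. Write $\omega_i=dz_i$ on the neck. The Riemann bilinear relation for this part gives
\[
\int_{\beta'}dz_1\wedge dz_2=\pm\oint z_1\,dz_2=t_e\cdot(\text{unit}),
\]
where the unit comes from transversality. The left side is an integer combination of $1$, $\tau$, $\eta$, $\zeta$, $\ell$ and $\tau\ell-\eta\zeta$, with $\ell=\log t/2\pi i$. It tends to zero with $t$, and $(\tau,\eta)$ is very general, so it vanishes identically. This contradicts $t_e\ne0$.
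\end{proof}

\subsection{Floors of genus two}

A \emph{double diagram} is defined like a pearl diagram, except that one floor $\pi:C\to E$ is smooth of genus two. Its \emph{sorted splitting} is a pearl diagram in which $C$ is replaced by two floors joined by one elevator, with all incoming elevators of $C$ attached to the first floor and all outgoing ones to the second.

\begin{lemma}\label{split}
If a double diagram is a general point of a component of its stratum consisting of limit curves of $\cV$, then either a sorted splitting of it is a limit curve of $\cV$, or $\cV$ drops genus.
\end{lemma}

\begin{proof}
We use the notation of Section \ref{sec:kani}. Divide the ends $p_i\in C$ of elevators into $r$ \emph{blocks}, according to the components of $\Gamma\setminus\{C\}$. The signed weights in a block $K$ sum to zero. Let $m_K\ge2$ be the number of its ends, let $w_K$ be the greatest common divisor of their weights, and put
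\[
s_K=\sum_{i\in K}\pm\frac{w_i}{w_K}\,p_i\in J .
\]
The conditions \eqref{divisor} on the other floors say that the norm of $s_K$ is a prescribed rational multiple $c_K\eta$, up to torsion. On $C$ the condition is $\sum w_Ks_K=\pi^*\eta$, so not all $c_K$ vanish. Thus, on a component of the stratum, $(s_K)$ lies in a translate $R\subset J^r$ of an abelian variety isogenous to $B^{r-1}$.

Let $Y$ be the space of configurations of distinct points $p_i$ that lie over $R$. The other floors vary in a smooth proper family over $Y$, from which the loci where two ends collide are removed. The fibers of $(p_i)_{i\in K}\mapsto s_K$ on distinct points have pure dimension $m_K-2$. So every component of $Y$ dominates $R$, and our component of the stratum dominates the modular curve.

Move $C$ to a reducible curve $E_1\cup E_2$, so that $J=E_1\times E_2$. Each block has ends of both signs, so on sorted configurations the map to $J^r$ is a surjective submersion. Hence the sorted configurations over $R$ are limits of points of $Y$. For a general one the ends are distinct and avoid the node. Their positions in $E$ satisfy only the block conditions, so no collision is forced on another floor. We are therefore done if $Y$ is irreducible.

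\emph{Blocks with $m_K\ge3$.} The map $C^{m_K}\to J$ is critical only where all the $p_i$ lie in one fiber of the hyperelliptic map. This locus has codimension at least two, so the Stein factorization is unramified. It is trivial because the map is onto on fundamental groups. The critical values lie on images of $C$ under multiplication by integers, and these contain no elliptic curve. Now $s_K$ is a general point of a translate of $B$ if $r\ge2$, and of a translate of $\pi^*E$ if $r=1$. So the fiber over $s_K$ is smooth and connected, and such a block does not affect irreducibility.

\emph{Blocks with $m_K=2$.} Here $s_K=x-y$, and this map has degree two. If $r=1$, both solutions on $E_1\cup E_2$ have $x$ and $y$ on different components, so both are sorted. Suppose $r\ge2$. The pairs $x\ne y$ over the relevant translate of $B$ form a double cover $Y_K$ of it. Each component of $Y_K$ dominates $C$, so the cover is connected and ramified. For $r\ge3$, the pullbacks of these covers to $R$ are branched along translates of different abelian subvarieties. Their fiber product is then irreducible. The same is true if there is only one such cover.

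There remains the case $r=2$ and $m_1=m_2=2$. Here $Y$ can be reducible only if the two double covers of $R$ have the same branch locus. Suppose $c_1=0$, so that $c_2\neq 0$, and let $\eta$ vary. Then $s_1$ stays in a translate of $B$, so its branch locus is a union of linear curves in the surface swept out by $R$. On the other hand $s_2$ is a local isomorphism from this surface to $J$, and its branch locus is the preimage of the genus two curve $\{2x-K_C\}$. So the loci differ.

Thus $c_1,c_2\ne0$. By Riemann--Hurwitz each $Y_K$ then has $4a$ branch points. The maps $s_1,s_2$ on $R$ have degrees in the ratio $w_2^2:w_1^2$, so $w_1=w_2$. If the limit on $E_1\cup E_2$ is not sorted, then each $E_i$ carries the incoming end of one block and the outgoing end of the other. The node $E_1\cap E_2$ then has weight zero and is not a bridge. This limit curve is regular, and $\cV$ drops genus by Lemma \ref{local}(2).
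\end{proof}

The next lemma treats the building block mentioned in the introduction.

\begin{lemma}\label{block}
In the situation of Lemma \ref{split}, suppose that $C$ carries only two ends. Then $\cV$ drops genus.
\end{lemma}

\begin{proof}
Condition \eqref{divisor} reads $w(x-y)\sim\pi^*\eta$. So
\[
x-y=\pi^*(\eta/w)+\vartheta,\qquad \vartheta\in J[w].
\]
Intersection with $\vartheta$ is a homomorphism $H_1(B,\Z)\cong\Z^2\to\Z/w$. Its kernel contains a primitive class $\alpha$. Move $C$ to the cusp at which $\alpha$ vanishes. There $C$ becomes an elliptic curve $E''$ with two points $u,u'$ identified, where $u-u'$ is torsion. By the choice of $\alpha$, the class $x-y$ converges to a point $s$ of the generalized Jacobian. The image of $s$ in $E''$ is not torsion, because $\eta$ is very general.

On the pairs of points of $E''$ with this difference, the remaining $\C^*$-coordinate of $x-y$ is
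\[
\frac{\theta(u-x)\,\theta(u'-y)}{\theta(u-y)\,\theta(u'-x)},
\]
where $\theta$ is the odd theta function of $E''$. This is a function of degree two, and its zeros and poles are the pairs that meet the node. So both solutions of $x-y=s$ consist of smooth points. They are simple for general $\eta$, and hence they are the limits of the two solutions on nearby curves. We obtain a regular limit curve with a loop of weight zero, and Lemma \ref{local}(2) applies.
\end{proof}

\subsection{Colliding elevators}

Suppose that two elevators $e_1,e_2$ leave the same floor of a pearl diagram and that $x_{e_1}-x_{e_2}$ is not constant on the stratum. Since the stratum is open in a compact torsor, their lower ends collide along a divisor. The stable limit has a rational component, where one elevator of weight $w_{e_1}+w_{e_2}$ branches into $e_1$ and $e_2$. If no other ends collide, this limit curve is regular. We call two elevators \emph{parallel} if they have the same lower floor, the same upper floor and the same winding number.

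\begin{lemma}\label{parallel}
Let $e_1,e_2$ be parallel elevators in a pearl diagram that is a limit of $\cV$. Suppose that, at a general point of the divisor where their lower ends collide, the only other possible collision is that of their upper ends. Then $\cV$ drops genus or has a pearl diagram with one more floor as a limit.
\end{lemma}

\begin{proof}
If the upper ends stay distinct, use the face of the length polytope on which only $l_{e_1}$ and $l_{e_2}$ vanish. The rational component merges with the upper floor and raises its genus to two. Lemma \ref{split} then applies.

Suppose that the upper ends also collide. The two rational components form a curve $B_0$ of arithmetic genus one. It is attached to the rest of the curve at points $q,q'$ by elevators $e,e'$ of the same weight $w$. This limit curve fails to be regular in one equation, namely the vanishing of the $B$-period $\Psi$ of $\omega_1$ on $B_0$.

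Let $\omega$ be the normalized holomorphic form on the genus one part. The $A$-period of $\omega_1=dz_1$ there is zero, so the bilinear relation expresses $\Psi$ as the sum of the integrals of $\pm z_1\omega$ around the necks $e$ and $e'$. The floors are unramified over $E$ and $\omega$ has no zeros, so
\[
\Psi=t_e\cdot(\text{unit})+t_{e'}\cdot(\text{unit}).
\]
Hence $\Psi=0$ is one more monomial equation, $t_e/t_{e'}=\text{unit}$. It is independent of \eqref{monomial}, which involves only the product $t_et_{e'}$. The proof of Lemma \ref{local} goes through, with the extra condition $l_e=l_{e'}$ on the length polytope. The same argument applies when $B_0$ is replaced by a smooth or irreducible nodal curve of genus one.

Now pass to the face that smooths $B_0$. Its stratum contains a modular curve of triples $(B_0,q,q')$ with $w(q-q')\sim0$. Go to a cusp at which $q-q'$ lies in the identity component. Then $B_0$ acquires a loop of weight zero, and $\cV$ drops genus.
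\end{proof}

\begin{proof}[Proof of Theorem \ref{drop}]
By Lemma \ref{enough}, we may assume that $\cV$ does not drop genus and seek a contradiction. For a floor $v$ of a pearl diagram, let $w(v)\le d_2$ be the total weight entering it. Define the \emph{area} of the diagram to be
\[
\sum_v w(v)\deg\pi_v\le d .
\]
Among the pearl diagrams that are limits of $\cV$, which exist by Lemma \ref{pearl}, take those with the largest number $n$ of floors. Among these choose one of largest area.

\emph{Step 1: $n\ge2$.} If $n=1$, the elevators are $g-1$ loops with independent positions. Suppose that two of them have winding numbers $k_1<k_2$. Collide their lower ends; no other ends collide. Then pass to the face on which the first loop has length zero. The pairs (weight, winding number) change by
\[
(w_1,k_1),\ (w_2,k_2)\ \longmapsto\ (w_1+w_2,k_1),\ (w_2,k_2-k_1),
\]
and the area increases. So all the loops are parallel, and Lemma \ref{parallel} gives a diagram with two floors.

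\emph{Step 2: lone elevators.} Call an elevator $e$ from $v$ to $v'\ne v$ \emph{lone} if it is the only edge of length zero on some face of the length polytope. Contracting it gives a double diagram, and Lemma \ref{split} gives a sorted splitting with $n$ floors. The weight entering each of the two new floors is $w(v)+w(v')-w_e$, and their total degree is unchanged. Since the area cannot increase, $w(v)=w(v')=w_e$. So a lone elevator is the only edge leaving $v$ and the only edge entering $v'$.

\emph{Step 3: no parallel elevators join distinct floors.} Suppose that $e_1,e_2$ are parallel and go from $v$ to $v'\ne v$. We verify the hypothesis of Lemma \ref{parallel}, which then contradicts the maximality of $n$.

Suppose another pair of ends collides along the same divisor. The difference of their positions defines a linear form on cycles, which must be a non-zero multiple of the form defined by $x_{e_1}-x_{e_2}$. In particular it is non-zero on the cycle $e_1-e_2$. Unless the pair consists of the two upper ends, it therefore involves one of $e_1,e_2$ and a third edge $e_3$. The resulting linear relation shows that $\{e_1,e_2,e_3\}$ is a cut of $\Gamma$.

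The edge $e_3$ crosses this cut in the opposite direction to $e_1$ and $e_2$. Raising one side of the cut shortens only $e_3$, so $e_3$ is lone. It enters $v$ or leaves $v'$, and by Step 2 that floor carries only these three ends. On the divisor the three ends would all have the same image in $E$. Then \eqref{divisor} would make $\eta$ a torsion point, which it is not.

\emph{End of the argument.} Start from a general point of the length polytope and raise a single floor $v$. The first edges to reach length zero are parallel to each other. By Step 3 there is just one, so it is lone. By Step 2 it is the only edge leaving $v$. This holds for every $v$, so $\Gamma$ is a cycle of $g-1\ge3$ floors. Contracting one of its elevators gives a floor of genus two with two ends. By Lemma \ref{block}, $\cV$ drops genus.
\end{proof}

\section{Proof of Theorem \ref{mono}}\label{sec:mono}

\subsection{Intersections with a translate}

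Let $\beta$ have type $(1,d)$ with $d\ge2$. Consider the pearl diagram whose only floor is $E$ itself, with two loops of winding number one and weights $1$ and $d-1$. The $\C^*$-coordinate on the floor is
\[
\varphi(z)=\frac{\theta(z-x_1)}{\theta(z-x_1-\zeta)}\left(\frac{\theta(z-x_2)}{\theta(z-x_2-\zeta)}\right)^{d-1},
\]
and the stratum is parameterized by $\delta=x_2-x_1\in E\setminus\{0,\pm\zeta\}$. The nearby smooth curves have genus three and are full.

Fix a small $t$, and with it the surface $A$. The equations \eqref{monomial} determine $t_1$ and $t_2^{d-1}$. The unit in the second equation is, to leading order, the ratio of the leading coefficients of $\varphi$ at $x_2+\zeta$ and at $x_2$. So over any compact part of the stratum, the nearby curves in $A$ are parameterized by the covering $X$ defined by a $(d-1)$-st root of
\[
U(\delta)=\theta(\delta-\zeta)\,\theta(\delta+\zeta)/\theta(\delta)^2 .
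\]
The covering $X$ is connected because $U$ has a simple zero.

\begin{proof}[Proof of part 1]
The Jacobian of a full genus three curve, with its map to $A$, is obtained by gluing the dual of $A$ to an elliptic curve $B$ along an antisymplectic identification of $B[d]$ with the kernel of the polarization \cite[\S12.1]{BL}. These data form a connected modular curve. By the Torelli theorem they determine the map $C\to A$ up to translation and sign. So there are at most two full components, and if there are two, they are exchanged by $-1$. But the connected family $X$ is preserved by $-1$.
\end{proof}

\begin{proof}[Proof of part 2]
Lift the curves to $\C^2/(\Lambda_\fb+\langle h\rangle)$, and rename this surface $A$. We must show that, for each torsion point $c\ne0$ of $A$, the monodromy of the full genus three component is transitive on the $2d$ pairs with $f(x)-f(y)=c$.

Acting by $SL_2(\Z)$ on $(a_2,b_2)$, we make the $b_2$-coordinate of $c$ zero. Then $c$ is a point of the $\C^*$-extension of $E$. Let $\kappa$ be its image in $E$. If $\kappa=0$, replace $a_2$ by $a_2+a_1$ and $b_1$ by $b_1-d\,b_2$. The new basis is adapted, the $b_2$-coordinate is still zero, and now $\kappa\ne0$.

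On the floor, the pairs are the solutions of $\varphi(z+\kappa)=\lambda\varphi(z)$ for a constant $\lambda$. With $u_i=z-x_i$, this equation is
\[
F(u_1)F(u_2)^{d-1}=\lambda,\qquad F(u)=\frac{\theta(u+\kappa)\,\theta(u-\zeta)}{\theta(u)\,\theta(u+\kappa-\zeta)} .
\]
For general $\delta=u_1-u_2$ it has $2d$ simple solutions, which account for all the pairs. Let $Z$ be the part of this curve that dominates the $\delta$-curve. We need its pullback to $X$ to be irreducible.

The function $F$ has degree two, with four branch values in $\C^*$. Our curve is the fiber product of the double covers $F(u_2)=s$ and $F(u_1)=\lambda s^{1-d}$ of the $s$-line. These have $4$ and $4(d-1)$ branch points in $\C^*$, so $Z$ is irreducible when $d\ge3$. Near $(u_1,u_2)=(\zeta,0)$, the function $u_1-\zeta$ vanishes to order $d-1$ in $u_2$. So $\delta-\zeta$ is a local coordinate there and $U$ has a simple zero on $Z$. The pullback to $X$ is therefore irreducible.

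When $d=2$ the covering $X$ is trivial. If the fiber product is reducible, its components are of the form $u_1=u_2+\text{const}$ and $u_1=-u_2+\text{const}$. Only the second dominates the $\delta$-curve, so $Z$ is again irreducible.
\end{proof}

\subsection{Transpositions}

It remains to prove part 3. Since $h$ has order $d_2$, we can change the adapted basis, keeping $\Lambda_\fb$, so that $h=a_2$. Put
\[
s_1=d_1a_1+a_2,\qquad s_2=-d_1a_1-(d_2-1)a_2,\qquad s_3=a_2 .
\]
Take six distinct points $p_i,q_i\in\P^1$, set $X_i=(x-p_i)/(x-q_i)$, and consider
\[
f_0=\prod_i X_i^{s_i}=\big(\Phi^{d_1},\ \Phi\,X_2^{2-d_2}X_3\big):\P^1\dashrightarrow(\C^*)^2,\qquad\Phi=X_1/X_2 .
\]
Its Newton polygon is a hexagon of area $d$ with primitive sides $\pm s_i$. So $f_0$ is birational onto a curve of arithmetic genus $d-2$ in the toric surface.

Glue $p_i$ to $q_i$ and smooth the three nodes with parameters $t_i$. Normalize $(\omega_1,\omega_2)$ to have period $s_i$ on the $i$-th vanishing cycle, and let $B_i$ be the dual cycles. We require that the period over $B_1+B_2+B_3$ vanish. Since $s_2=-s_1-(d_2-2)s_3$, this says
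\[
t_1=t_2\cdot(\text{unit}),\qquad t_3=t_2^{d_2-2}\cdot(\text{unit}).
\]
Name the periods over $B_1$ and $B_2$ as $b_1-b_2$ and $-b_2$. We obtain a genus three curve of class $\sum s_i\wedge B_i=\beta$ with lattice $\Lambda_\fb+\langle h\rangle$. By part 1 it belongs to the family $V_\fb(\{h\})$ with $A$ varying. Fixing a small $t_2$, we can thus lift any compact family of six-point configurations to that family, and transversal double points of $f_0$ persist.

\begin{lemma}\label{jets}
A general $f_0$ has $d-2$ transversal double points. The monodromy of these double points around any irreducible divisor in $M_{0,6}$ is trivial or a transposition. In the second case, the general map in the divisor is an immersion.
\end{lemma}

\begin{proof}
Contracting a first order deformation with the invariant $2$-form gives a section $\sigma$ of $K_{\P^1}(\sum p_i+\sum q_i)\cong\mathcal O(4)$. Including torus translations, the whole family gives all sections, and a general point of a divisor gives a hyperplane of them. The following degeneracies impose linear conditions on $\sigma$ if they persist.
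\begin{itemize}
\item A branch ramified to order $m$ at $x$ forces $\sigma$ to vanish to order $m$ at $x$.
\item A double cusp at $x$ that is not ordinary imposes a second condition on the $2$-jet at $x$.
\item A smooth branch $y$ through an ordinary cusp $x$ determines $\sigma(y)$ from the $2$-jet at $x$.
\item Two tangent smooth branches $x,y$ impose a relation between $\sigma(x)$ and $\sigma(y)$. Higher tangency imposes a second relation, between the $1$-jets.
\end{itemize}
Any two of these conditions that we need to compare involve a subscheme of length at most four, so they are independent on $\mathcal O(4)$. Thus the general map has no degeneracy. The general map in a divisor has at most one, which is an isolated ordinary cusp or a simple tangency. A cusp absorbs one double point and a simple tangency absorbs two. All other double points stay transversal.
\end{proof}

\begin{proof}[Proof of part 3]
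The $d-2$ double points of $f_0$ account for all the nodes. They are the pairs $x\ne y$ with
\begin{equation}\label{pairs}
\Phi(y)=\varepsilon\,\Phi(x),\qquad \frac{X_3(y)}{X_3(x)}=\rho:=\varepsilon^{-1}\left(\frac{X_2(y)}{X_2(x)}\right)^{d_2-2},\qquad\varepsilon^{d_1}=1,
\end{equation}
and $\varepsilon^{\pm1}$ records the class. Fix all the points except $p_3$ in general position. The first equation, with the diagonal removed, defines an irreducible curve, since $\Phi$ has degree two and general branch values. Call it $Y_\varepsilon$, after dividing by the exchange of $x$ and $y$ when $\varepsilon=\pm1$. The second equation defines $p_3$ as a rational function on $Y_\varepsilon$. So moving $p_3$ acts transitively on each class.

The fundamental group of the punctured $p_3$-line is generated by loops around $p_1,q_1,p_2,q_2$ and by \emph{interior} loops, which go around divisors in $M_{0,6}$. Let $a$ be one of the four points. The fiber of $p_3$ over $a$ satisfies
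\[
(y-a)(x-q_3)=\rho\,(x-a)(y-q_3).
\]
The solutions that move with $q_3$ are simple, because $q_3$ is general. The others are of two kinds.
\begin{itemize}
\item Points with $y=a$ and $\rho=0$, or symmetrically $x=a$ and $\rho=\infty$. In the first case $p_3-a=(y-a)+O(\rho)$. The coefficient of $\rho$ depends on $q_3$, so the zero is simple.
\item The point $x=y=a$, when $\varepsilon\ne1$. Here $\rho=\varepsilon^{\pm1}\ne1$. The coefficient of $(x-a)^2$ in $p_3-a$ depends on $q_3$, so the zero has order at most two. If $\varepsilon=-1$ the point is fixed by the exchange, and the zero is simple on $Y_\varepsilon$.
\end{itemize}
So each of the four loops acts trivially on a class with $\varepsilon=\pm1$, and by at most one transposition on any other class.

With Lemma \ref{jets}, this shows that the transitive action on each class is generated by transpositions. It is therefore the full symmetric group. A class with $\varepsilon\ne\pm1$ has $2d_2\ge6$ elements, and four transpositions cannot act transitively on it. Hence on every class with at least two elements, some interior loop acts non-trivially. By Lemma \ref{jets}, this loop exchanges two nodes of that class and fixes all the other nodes.

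So far $A$ has varied. The transposition just found is the monodromy around a divisor in $\cW$ of immersed curves with two tangent branches. This divisor dominates the moduli of $A$. Otherwise some abelian surface would carry a three-dimensional family of such curves. By (F1), the two points of tangency would then impose only one condition on $H^0(K)$. The curves would be hyperelliptic, contrary to (F3).

The transposition is therefore realized with $A$ fixed. The monodromy group for fixed $A$ is normalized by the loops considered above, and these act on the class through its full symmetric group. So it contains every transposition of two nodes of the class.
\end{proof}

\begin{thebibliography}{CHT25}

\bibitem[BL]{BL} C.~Birkenhake and H.~Lange, \emph{Complex abelian varieties}, 2nd ed., Springer, 2004.

\bibitem[Bl]{Bl} T.~Blomme, \emph{Tropical curves in abelian surfaces III: pearl diagrams and multiple cover formulas}, arXiv preprint, 2022.

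\bibitem[CHT23]{CHT23} K.~Christ, X.~He and I.~Tyomkin, \emph{On the Severi problem in arbitrary characteristic}, Publ. Math. IH\'ES \textbf{137} (2023).

\bibitem[CHT25]{CHT25} K.~Christ, X.~He and I.~Tyomkin, \emph{The irreducibility of Hurwitz spaces and Severi varieties on toric surfaces}, arXiv:2501.16238.

\bibitem[DS]{DS} T.~Dedieu and E.~Sernesi, \emph{Equigeneric and equisingular families of curves on surfaces}, Publ. Mat. \textbf{61} (2017).

\bibitem[Fay]{Fay} J.~Fay, \emph{Theta functions on Riemann surfaces}, Lecture Notes in Math. 352, Springer, 1973.

\bibitem[GI]{GI} T.~George and G.~Inchiostro, \emph{The cluster modular group of the dimer model}, arXiv:1909.12896.

\bibitem[Ha]{Ha} J.~Harris, \emph{On the Severi problem}, Invent. Math. \textbf{84} (1986).

\bibitem[Ka]{Ka} E.~Kani, \emph{Hurwitz spaces of genus 2 covers of an elliptic curve}, Collect. Math. \textbf{54} (2003).

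\bibitem[KO]{KO} R.~Kenyon and A.~Okounkov, \emph{Planar dimers and Harnack curves}, Duke Math. J. \textbf{131} (2006).

\bibitem[La]{La} L.~Lang, \emph{Monodromy of rational curves on toric surfaces}, arXiv:1902.08099.

\bibitem[LT]{LT} L.~Lang and I.~Tyomkin, \emph{A note on the Severi problem for toric surfaces}, arXiv:2007.11550.

\bibitem[Pi]{Pi} G.~P.~Pirola, \emph{Curves on generic Kummer varieties}, Duke Math. J. \textbf{59} (1989).

\bibitem[Za]{Za} A.~Zahariuc, \emph{The Severi problem for abelian surfaces in the primitive case}, J. Math. Pures Appl. \textbf{158} (2022).

\end{thebibliography}

\end{document}
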